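\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}

\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[dummy]{Remark}

\title{Affine structures on cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Campana--Peternell conjecture predicts that a projective manifold with big and nef tangent bundle is homogeneous, and hence rationally elliptic. We prove the rational ellipticity in every dimension. To do so we identify the real cotangent bundle of such a manifold with an affine variety, using the Moser theorem of Hu and Shende. We also show that exactly one affine variety is symplectomorphic to the cotangent bundle of a given closed flat manifold. In particular, for every $n$, an affine variety biholomorphic to $(\C^*)^n$ is isomorphic to $(\C^*)^n$.
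\end{abstract}

\maketitle

\section{Introduction}

A smooth affine variety $Y\subset\C^N$ carries the 1-form $\lambda=-\frac14\,d\rho\circ I$, where $\rho=|y|^2$ and $I$ is the complex structure. This makes $Y$ a Liouville manifold. By a theorem of Eliashberg and Gromov \cite[1.4.A]{EG}, any two exhausting strictly plurisubharmonic functions with complete Liouville flows define symplectomorphic forms. So, up to symplectomorphism, $(Y,d\lambda)$ depends only on the complex manifold underlying $Y$.

For a closed smooth manifold $Q$, an \emph{affine structure} on $T^*Q$ will mean a smooth affine variety which is symplectomorphic to $T^*Q$. Nothing is required of the symplectomorphism at infinity. All manifolds and varieties are connected and of positive dimension, and $T^*Q$ always denotes the real cotangent bundle.

Affine structures are rare. A simply connected closed manifold $Q$ is called \emph{rationally elliptic} if $\bigoplus_k\pi_k(Q)\otimes\Q$ is finite dimensional. McLean showed, by estimating the growth of wrapped Floer cohomology, that this is necessary for $T^*Q$ to have an affine structure \cite{McLean-wrapped}; see also \cite{Seidel, McLean-growth}, and \cite{Totaro} for a parallel question in real algebraic geometry. The standard examples are complexifications of compact homogeneous spaces.

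This note contains an existence theorem and a uniqueness theorem for affine structures. Each has a consequence whose statement involves no symplectic geometry.

Recall that a vector bundle $E$ on a projective manifold is \emph{nef}, respectively \emph{big}, if the line bundle $\cO(1)$ on the space $\PP(E)$ of lines in $E^*$ is so.

\begin{theorem}\label{thm:elliptic}
Let $M$ be a complex projective manifold whose tangent bundle is big and nef. Then $T^*M$ has an affine structure, and $M$ is simply connected and rationally elliptic.
\end{theorem}

\begin{corollary}\label{cor:ci}
For such an $M$, of complex dimension $n$, the cohomology ring is a complete intersection:
\[
H^*(M;\Q)\cong\Q[x_1,\dots,x_r]/(f_1,\dots,f_r),\qquad \deg x_i=2a_i,\quad \deg f_i=2b_i .
\]
The Poincar\'e polynomial of $M$ is $\prod_i(1-t^{2b_i})/(1-t^{2a_i})$, and the sum of the Betti numbers is at most $2^n$.
\end{corollary}

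Our interest comes from the conjecture of Campana and Peternell that a Fano manifold with nef tangent bundle is rational homogeneous \cite{CP}. It is known in low dimensions \cite{Kanemitsu} and in various special cases; see the survey \cite{MOSWW}. When the tangent bundle is also big, the holomorphic cotangent bundle is a symplectic resolution, and the conjecture is often stated in those terms \cite{Kaledin}. The theory of symplectic resolutions shows that $M$ then has no odd rational cohomology. To our knowledge, neither ellipticity nor the conclusions of Corollary~\ref{cor:ci} were known. We do not prove that $M$ is homogeneous, and our argument does require bigness.

The space of connections on an ample line bundle over $M$ has two real symplectic forms. One is the real part of a holomorphic symplectic form, and gives $T^*M$. The other is a K\"ahler form, available because this space is affine \cite{GW}. McLean's theorem needs both descriptions at once. The idea which lets us pass between them is due to Hu and Shende \cite{HS}: the first form vanishes on complex lines, so it can be joined to the second through symplectic forms, and a growth bound on its Poisson bracket makes the Moser flow complete.

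We turn to uniqueness. A closed flat manifold $B=\R^n/\Gamma$ has a complexification $B_\C=\C^n/\Gamma$, which is the quotient of $(\C^*)^n$ by a free action of a finite group. The plurisubharmonic function $|\Im w|^2$ on $\C^n/\Gamma$ shows that $B_\C$ is an affine structure on $T^*B$.

\begin{theorem}\label{thm:flat}
Let $Q$ be a closed manifold which is homotopy equivalent to a closed flat manifold $B$. Then every affine structure on $T^*Q$ is isomorphic, as an algebraic variety, to $B_\C$.
\end{theorem}

By the theorem of Eliashberg and Gromov, this gives:

\begin{corollary}\label{cor:torus}
A smooth affine variety which is biholomorphic to $(\C^*)^n$ is isomorphic to $(\C^*)^n$.
\end{corollary}

For $n=2$ this follows from the classification of the compactifications of $(\C^*)^2$ \cite{Simha, Ueda}. The same question for $\C^n$ is discussed in \cite{Zaidenberg}, and our method says nothing about it. Uniqueness can fail badly for cotangent bundles multiplied by $\C$ \cite{Li}.

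The symplectic content of Theorem~\ref{thm:flat} is the following statement, valid for every $Q$.

\begin{theorem}\label{thm:units}
Let $Y$ be an affine structure on $T^*Q$. Then every class in $H^1(Y;\Z)$ is represented by $\frac1{2\pi i}\,d\log a$ for some invertible regular function $a$ on $Y$.
\end{theorem}

Theorem~\ref{thm:elliptic} and Corollary~\ref{cor:ci} are proved in Section~\ref{sec:elliptic}, after preparations in Section~\ref{sec:twisted}. Theorems~\ref{thm:units} and~\ref{thm:flat} are proved in Sections~\ref{sec:units} and~\ref{sec:flat}, which can be read independently of the earlier ones. Section~\ref{sec:examples} has examples.

\subsection*{AI Statement}
This note was written by an AI model. Its proofs have not been formally verified.

\section{Twisted cotangent bundles}\label{sec:twisted}

Let $M$ be a projective manifold of dimension $n$, and fix an ample line bundle $A$. The differential operators of order at most one on $A$ form a vector bundle $E$, which sits in the Atiyah sequence
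\[
0\longrightarrow\cO_M\longrightarrow E\longrightarrow T_M\longrightarrow0 .
\]
Put
\[
W=\PP(E),\qquad H=\PP(T_M)\subset W,\qquad X=W\setminus H .
\]
Then $\cO_W(H)=\cO(1)$. A point of $X$ over $m\in M$ is a splitting of the sequence at $m$, that is, a connection on $A$ at $m$. Thus $X$ is an affine bundle over $M$, modelled on $\Omega^1_M$.

Choose local holomorphic coordinates $q_1,\dots,q_n$ and a local holomorphic frame $e$ of $A$. Writing a connection as $\nabla e=(\sum p_j\,dq_j)\otimes e$ gives coordinates $(q,p)$ on $X$. Replacing $e$ by $ge$ adds the closed form $d\log g$ to $\sum p_j\,dq_j$. Hence
\[
\Omega=\sum_j dp_j\wedge dq_j
\]
is a globally defined holomorphic symplectic form. It is algebraic, since we may use algebraic frames and \'etale coordinates.

The next fact is well known.

\begin{lemma}\label{lem:real}
There is a diffeomorphism $X\to T^*M$ which pulls back the canonical 1-form to a primitive $\alpha$ of $\Re\Omega$.
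\end{lemma}

\begin{proof}
Choose a Hermitian metric on $A$, and write $|e|^2=\exp(-\varphi)$. Its Chern connection has connection form $-\partial\varphi$. Subtracting this connection identifies $X$ smoothly with the total space of $\Omega^1_M$, and the tautological $(1,0)$-form becomes
\[
\vartheta=\sum_j p_j\,dq_j+\partial\varphi .
\]
Taking real parts identifies the total space of $\Omega^1_M$ with $T^*M$, and the canonical 1-form pulls back to $\alpha=\Re\vartheta$. Finally $d\vartheta=\Omega+\bar\partial\partial\varphi$, and the last term is purely imaginary.
\end{proof}

That $X$ is affine in the following situation was shown by Greb and Wong \cite{GW}. We repeat the argument because we need a particular embedding.

\begin{lemma}\label{lem:quadratic}
Suppose $T_M$ is big and nef. Then $-K_W$ is big and nef, and there is a closed algebraic embedding $(z_1,\dots,z_N):X\to\C^N$ such that each Poisson bracket $\{z_\mu,z_\nu\}$ is a polynomial of degree at most two in $z_1,\dots,z_N$.
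\end{lemma}

\begin{proof}
An extension of nef bundles is nef \cite[Thm.~6.2.12]{Lazarsfeld}, so $H$ is nef. It is big, because $H^{2n}=(H|_H)^{2n-1}$ and $H|_H$ is big and nef by hypothesis. Since $\det E=K_M^{-1}$, the canonical bundle formula for $\PP(E)$ reads
\[
K_W=-(n+1)H .
\]
This proves the first claim.

The basepoint-free theorem \cite[Thm.~3.3]{KM} states that a nef divisor $H$ is semiample if $H-K_W$ is big and nef. So there are a morphism $f:W\to W_0$ to a normal projective variety with $f_*\cO_W=\cO_{W_0}$, an integer $m>0$, and an effective ample Cartier divisor $H_0$ with $f^*H_0=mH$. After replacing $m$ by a multiple, we may assume that $H_0$ is very ample and that
\begin{equation}\label{eq:normal}
H^0(W,mH)\otimes H^0(W,mH)\longrightarrow H^0(W,2mH)
\end{equation}
is surjective.

We claim that $X$ contains no complete curve. A morphism $C\to X$ from a smooth projective curve gives a holomorphic connection on the pullback of $A$. That pullback therefore has degree zero. As $A$ is ample, $C$ maps into a single fibre of $X\to M$. The fibre is an affine space, so the morphism is constant.

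Now $X=f^{-1}(W_0\setminus H_0)$, so $f:X\to W_0\setminus H_0$ is proper. By the claim it is finite, and since $f_*\cO_W=\cO_{W_0}$ it is an isomorphism.

Let $P_k\subset\cO(X)$ be the space of regular functions which have degree at most $k$ on each fibre of $X\to M$. Equivalently, $P_k=H^0(W,kH)$. Choose a basis $1,z_1,\dots,z_N$ of $P_m$. Because $H_0$ is very ample, the $z_\mu$ embed $X$ as a closed subvariety of $\C^N$. In the coordinates $(q,p)$, the bracket is, up to sign,
\[
\{g,h\}=\sum_j\left(\frac{\partial g}{\partial p_j}\frac{\partial h}{\partial q_j}-\frac{\partial g}{\partial q_j}\frac{\partial h}{\partial p_j}\right).
\]
Hence $\{P_m,P_m\}\subset P_{2m-1}\subset P_{2m}$. By \eqref{eq:normal}, every element of $P_{2m}$ is a polynomial of degree at most two in the $z_\mu$.
\end{proof}

\section{Proof of Theorem \ref{thm:elliptic}}\label{sec:elliptic}

We use the following two results.

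\begin{theorem}[Hu--Shende {\cite[Cor.~1.6]{HS}}]\label{thm:HS}
Let $X\subset\C^N$ be a smooth affine variety with its Liouville form $\lambda$. Let $\Omega'$ be a holomorphic symplectic form on $X$ for which the brackets of the coordinate functions are polynomials of degree at most two in the coordinates. If $\Im\Omega'=d\alpha$ for a smooth real 1-form $\alpha$, then there is a diffeomorphism $\Psi$ of $X$ such that $\Psi^*\lambda-\alpha$ is exact.
\end{theorem}

\begin{theorem}[McLean \cite{McLean-wrapped}]\label{thm:McLean}
If $Q$ is a simply connected closed manifold and $T^*Q$ is symplectomorphic to a smooth affine variety, then $Q$ is rationally elliptic.
\end{theorem}

Embed $X$ as in Lemma~\ref{lem:quadratic}, and take $\alpha$ from Lemma~\ref{lem:real}. The form $\Omega'=i\Omega$ has $\Im\Omega'=\Re\Omega=d\alpha$, and its brackets are constant multiples of those of $\Omega$. So Theorem~\ref{thm:HS} gives symplectomorphisms
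\[
T^*M\;\cong\;(X,\Re\Omega)\;\cong\;(X,d\lambda).
\]
Thus $X$ is an affine structure on $T^*M$.

A projective manifold with big and nef anticanonical bundle is simply connected \cite{Takayama}. By Lemma~\ref{lem:quadratic} this applies to $W$. As $W$ is a $\PP^n$-bundle over $M$, the manifold $M$ is simply connected too. Theorem~\ref{thm:McLean} now shows that $M$ is rationally elliptic. \qed

\begin{proof}[Proof of Corollary~\ref{cor:ci}]
We saw in the proof of Lemma~\ref{lem:quadratic} that $H$ is semiample. So $\cO(1)$ is semiample and big on $\PP(T_M)$. Consequently the morphism from the holomorphic cotangent bundle of $M$ to $\operatorname{Spec}\bigoplus_kH^0(M,\operatorname{Sym}^kT_M)$ is projective and birational, and the zero section is one of its fibres. The fibres of a projective birational morphism from a smooth algebraic symplectic variety to a normal variety have no rational cohomology in odd degrees \cite{Kaledin}. Hence $\chi(M)>0$.

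By a theorem of Halperin \cite{Halperin}, \cite[\S32]{FHT}, the cohomology ring of a rationally elliptic space with positive Euler characteristic is the quotient of a polynomial ring on generators $x_1,\dots,x_r$ of even degree by a homogeneous regular sequence $f_1,\dots,f_r$. Moreover the presentation can be chosen and ordered so that $b_i>a_i$ for all $i$. The formula for the Poincar\'e polynomial follows. Comparing degrees gives $\sum(b_i-a_i)=n$, and setting $t=1$ gives
\[
\dim H^*(M;\Q)=\prod_i\frac{b_i}{a_i}\le\prod_i(1+b_i-a_i)\le\prod_i2^{b_i-a_i}=2^n.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:units}}\label{sec:units}

We will move the zero section along a closed 1-form which extends to a compactification of $Y$. Its Liouville class then grows linearly in time, whereas $\rho$ grows only sublinearly on it. After rescaling by the Liouville flow, we obtain Lagrangians in a fixed compact set whose Liouville classes are unbounded, unless the form was exact. In a cotangent bundle this cannot happen. The use of Liouville classes to measure subsets of a cotangent bundle goes back to Sikorav \cite{Sikorav-rigidity}.

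By resolution of singularities, $Y$ has a smooth projective compactification $\overline Y$ whose boundary is the support of an effective very ample divisor; see for instance \cite[\S4b]{Seidel}. Since the symplectomorphism type does not depend on the embedding, we may assume that the closure of $Y\subset\C^N$ in $\PP^N$ is this smooth variety $\overline Y$.

For $y\in Y$, let $y^T$ be the orthogonal projection of the position vector $y$ to $T_yY$, and put $\tau=|y^T|^2\le\rho$. Then $\nabla\rho=2y^T$ for the induced metric $g=d\lambda(\cdot,I\cdot)$. The Liouville vector field is $Z=\frac12y^T$, and
\[
Z\rho=\tau .
\]
We write $\phi_t$ for its flow, so that $\phi_t^*\lambda=e^t\lambda$.

\subsection{The Liouville flow}

\begin{lemma}\label{lem:radial}
There are constants $C,\delta>0$ such that $\rho-\tau\le C\rho^{1-\delta}$ outside a compact subset of $Y$.
\end{lemma}

\begin{proof}
The function $\rho-\tau=|y-y^T|^2$ is semialgebraic. For large $r$, choose a point $y(r)$ at which it attains its maximum on the compact set $\{\rho=r\}$. This choice can be made semialgebraic in $r$. Then $y(r)$ is given for large $r$ by a convergent Puiseux series in $1/r$. Since $|y(r)|^2=r$, the series has the form
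\[
y(r)=r^{1/2}y_0+O(r^{(1-\delta)/2})
\]
for some $\delta>0$. Differentiating term by term gives $y(r)-2r\,y'(r)=O(r^{(1-\delta)/2})$. The vector $2r\,y'(r)$ is tangent to $Y$, and $y^T$ is the tangent vector closest to $y$. So $|y-y^T|^2=O(r^{1-\delta})$ at $y(r)$.
\end{proof}

\begin{lemma}\label{lem:shrink}
There are constants $r_0\ge1$ and $c\ge0$ such that, for every $r\ge r_0$, the map $\phi_{-(\log r+c)}$ carries $\{\rho\le r\}$ into $\{\rho\le r_0\}$.
\end{lemma}

\begin{proof}
Choose $r_0\ge1$ so that on $\{\rho\ge r_0\}$ the estimate of Lemma~\ref{lem:radial} holds and $C\rho^{-\delta}\le\frac12$. There $Z\rho\ge\rho(1-C\rho^{-\delta})$. So the backward flow takes a point of $\{r_0\le\rho\le r\}$ to the level $r_0$ in time at most
\[
\int_{r_0}^r\frac{du}{u(1-Cu^{-\delta})}\le\int_{r_0}^r\left(\frac1u+\frac{2C}{u^{1+\delta}}\right)du\le\log r+\frac{2C}\delta .
\]
Since $\rho$ never increases along the backward flow, we may take $c=2C/\delta$.
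\end{proof}

\subsection{The flow of a closed form}

Let $\theta$ be a smooth closed real 1-form on $\overline Y$, and define a vector field $V$ on $Y$ by $\iota_Vd\lambda=\theta$.

\begin{lemma}\label{lem:slow}
The flow $\psi_s$ of $V$ exists for all time. It preserves $d\lambda$, and $[\psi_s^*\lambda-\lambda]=s[\theta]$ in $H^1(Y;\R)$. For every compact set $K\subset Y$,
\[
\max_K\,\rho\circ\psi_s=o(s)\qquad\text{as }s\to\infty .
\]
\end{lemma}

\begin{proof}
We have
\[
V\rho=2g(V,y^T)=2\,d\lambda(V,Iy^T)=2\,\theta(Iy^T).
\]
Since $\overline Y$ is a compact submanifold of $\PP^N$, the form $\theta$ is bounded for the Fubini--Study metric
\[
|w|^2_{FS}=\frac{|w|^2}{1+\rho}-\frac{|\langle w,y\rangle|^2}{(1+\rho)^2},
\]
where $\langle\cdot,\cdot\rangle$ is the Hermitian product. The tangent space $T_yY$ is a complex subspace, so $\langle y^T,y\rangle=\tau$. Therefore
\[
|Iy^T|^2_{FS}=\frac{\tau(1+\rho-\tau)}{(1+\rho)^2}\le\frac{1+\rho-\tau}{1+\rho},
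\]
which tends to zero at infinity by Lemma~\ref{lem:radial}. Thus $V\rho$ tends to zero at infinity.

In particular $V\rho$ is bounded. As $\rho$ is proper, the flow is complete. Given $\epsilon>0$, choose $R\ge\max_K\rho$ such that $|V\rho|\le\epsilon$ on $\{\rho\ge R\}$. Then $\rho\circ\psi_s\le R+\epsilon s$ on $K$ for all $s\ge0$, which proves the growth estimate.

Finally, Cartan's formula gives $\frac d{ds}\psi_s^*\lambda=\psi_s^*\bigl(\theta+d(\lambda(V))\bigr)$. This form is closed and cohomologous to $\theta$.
\end{proof}

\subsection{Moving the zero section}

\begin{lemma}\label{lem:b1}
$H^1(\overline Y;\R)=0$.
\end{lemma}

\begin{proof}
Let $\Phi:Y\to T^*Q$ be a symplectomorphism, and let $\pi:T^*Q\to Q$ be the projection. Translation along the fibres by a closed 1-form $\xi$ on $Q$ adds $\pi^*\xi$ to the canonical form $\lambda_{can}$. Composing $\Phi$ with such a translation, we may assume that $\Phi^*\lambda_{can}-\lambda$ is exact. Let $j:Q\to Y$ be the zero section followed by $\Phi^{-1}$. It is a homotopy equivalence, and $j^*\lambda$ is exact.

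Let $\theta$ and $\psi_s$ be as above, and put $\xi=j^*\theta$. For real numbers $s,t$, consider the Lagrangian embedding
\[
j_{s,t}=\Phi\circ\phi_{-t}\circ\psi_s\circ j:Q\longrightarrow T^*Q .
\]
By Lemma~\ref{lem:slow},
\[
[j_{s,t}^*\lambda_{can}]=\kappa[\xi],\qquad\text{where }\kappa=se^{-t}.
\]
Also $\pi\circ j_{s,t}$ is homotopic to the identity. So translating $j_{s,t}(Q)$ by $-\kappa\xi$ yields an exact Lagrangian $L_{s,t}$. These form a smooth family of closed exact Lagrangians, and $L_{0,0}$ is the zero section. Hence each $L_{s,t}$ is the image of the zero section under a compactly supported Hamiltonian isotopy.

By Sikorav's theorem \cite{Sikorav-gf}, such a Lagrangian has a generating function quadratic at infinity. That is, there is a smooth function $S(q,\eta)$ on some $Q\times\R^k$, equal to a nondegenerate quadratic form in $\eta$ outside a compact set, with
\[
L_{s,t}=\{(q,\partial_qS(q,\eta)):\partial_\eta S(q,\eta)=0\}.
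\]

Fix a smooth loop $\gamma:\R/\Z\to Q$. Write $\gamma^*\xi=\ell\,du+dh$, where $\ell=\int_\gamma\xi$ and $h$ is a function on $\R/\Z$. The function
\[
(u,\eta)\longmapsto S(\gamma(u),\eta)+\kappa h(u)
\]
on $\R/\Z\times\R^k$ differs from a nondegenerate quadratic form in $\eta$ by a $C^1$-bounded function. By the usual minimax argument it has a critical point. This gives a point $(\gamma(u),p)\in L_{s,t}$ with $p(\dot\gamma(u))=-\kappa h'(u)$. Translating back, the covector $p'=p+\kappa\xi$ at $\gamma(u)$ satisfies
\begin{equation}\label{eq:covector}
p'\in j_{s,t}(Q),\qquad p'(\dot\gamma(u))=\kappa\ell .
\end{equation}

We now choose $t$ as a function of $s>0$. With $r_0$ and $c$ as in Lemma~\ref{lem:shrink}, put
\[
r(s)=\max\Bigl(r_0,\ \max_{j(Q)}\rho\circ\psi_s\Bigr),\qquad t=\log r(s)+c .
\]
By Lemma~\ref{lem:shrink}, $j_{s,t}(Q)$ lies in the compact set $\Phi(\{\rho\le r_0\})$, which does not depend on $s$. So \eqref{eq:covector} bounds $|\kappa\ell|$ independently of $s$. On the other hand, $\kappa=e^{-c}s/r(s)$ tends to infinity by Lemma~\ref{lem:slow}. Hence $\ell=0$.

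As $\gamma$ was arbitrary, $\xi$ is exact, and therefore so is $\theta|_Y$. The restriction map $H^1(\overline Y;\R)\to H^1(Y;\R)$ is injective, because the boundary has real codimension two. So $\theta$ is exact on $\overline Y$.
\end{proof}

\subsection{Construction of the units}

Let $D_1,\dots,D_m$ be the components of $\overline Y\setminus Y$. Residues give an exact sequence
\[
H^1(\overline Y;\Z)\longrightarrow H^1(Y;\Z)\longrightarrow\bigoplus_i\Z\,D_i\longrightarrow H^2(\overline Y;\Z).
\]
The first group is torsion free, so it vanishes by Lemma~\ref{lem:b1}. By Hodge theory $H^1(\overline Y,\cO)=0$ as well, and so $\operatorname{Pic}\overline Y$ injects into $H^2(\overline Y;\Z)$.

Let $v\in H^1(Y;\Z)$. Its residue is a divisor with zero class in $H^2(\overline Y;\Z)$, hence is the divisor of a rational function $a$. This function is regular and invertible on $Y$. The classes $v$ and $[\frac1{2\pi i}d\log a]$ have the same residue, so they are equal. \qed

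\section{Proof of Theorem \ref{thm:flat}}\label{sec:flat}

We need the fact, due to Gabber and Loeser \cite{GL}, that twisted cohomology detects constructible sheaves on a torus. It has been used by Liu, Maxim and Wang \cite{LMW} to recognize tori among algebraic varieties, and Lemma~\ref{lem:iso} below is an argument of the same kind. We include the short proofs. Constructibility is meant in the algebraic sense, and coefficients are in $\C$.

\begin{lemma}[\cite{GL}]\label{lem:mellin}
Let $\mathcal K$ be a bounded constructible complex on $(\C^*)^n$. If $H_c^*(\mathcal K\otimes\cL)=0$ for every local system $\cL$ of rank one, then $\mathcal K=0$.
\end{lemma}

\begin{proof}
First let $n=1$. A simple perverse sheaf $\mathcal S$ on $\C^*$ is either a skyscraper, or $j_*\mathcal V[1]$ for an irreducible local system $\mathcal V$ on a Zariski open subset $j:U\to\C^*$. The groups $H^k_c(\mathcal S\otimes\cL)$ vanish unless $k=0$ or $1$, and $H^1_c(\mathcal S\otimes\cL)\ne0$ exactly when $\mathcal S\cong\cL^{-1}[1]$. The Euler characteristic is $1$ for a skyscraper, and otherwise it is
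\[
\sum_{x\in\C^*\setminus U}\bigl(\operatorname{rank}\mathcal V-\dim(j_*\mathcal V)_x\bigr).
\]
So it is positive unless $\mathcal S[-1]$ is a local system on all of $\C^*$, which then has rank one.

Let $\mathcal P_i$ be the perverse cohomology sheaves of $\mathcal K$. Choose $\cL$ so that $\cL^{-1}[1]$ is not a constituent of any $\mathcal P_i$. Then $H^i_c(\mathcal K\otimes\cL)=H^0_c(\mathcal P_i\otimes\cL)$, and its dimension is the sum of the Euler characteristics of the constituents of $\mathcal P_i$. Hence every constituent is a shifted local system of rank one.

Suppose $\mathcal K\neq0$, and let $i$ be maximal with $\mathcal P_i\ne0$. Choose a new $\cL$ so that $\cL^{-1}[1]$ is a quotient of $\mathcal P_i$. Then $H_c^{i+1}(\mathcal K\otimes\cL)=H^1_c(\mathcal P_i\otimes\cL)$ surjects onto $H^2_c(\C^*)\ne0$, a contradiction.

For $n>1$, let $p:(\C^*)^n\to\C^*$ be the last coordinate, and let $\cL'$ be a rank one local system pulled back from the first $n-1$ coordinates. By the projection formula, $Rp_!(\mathcal K\otimes\cL')$ satisfies the hypothesis on $\C^*$, so it vanishes. By base change, the restriction of $\mathcal K$ to each fibre of $p$ satisfies the hypothesis on $(\C^*)^{n-1}$. By induction all these restrictions vanish.
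\end{proof}

\begin{lemma}\label{lem:iso}
Let $Y$ be a smooth variety of dimension $n$. A morphism $a:Y\to(\C^*)^n$ which is a homotopy equivalence is an isomorphism.
\end{lemma}

\begin{proof}
The source and target are complex manifolds of the same dimension, so $a^!\C=\C$. Adjunction gives a map $Ra_!\C\to\C$; let $\mathcal K$ be its cone. For a local system $\cL$, Poincar\'e duality identifies the induced map
\[
H_c^k(Y,a^*\cL)\longrightarrow H^k_c((\C^*)^n,\cL)
\]
with $a_*:H_{2n-k}(Y,a^*\cL)\to H_{2n-k}((\C^*)^n,\cL)$. The latter is an isomorphism, as $a$ is a homotopy equivalence. So $\mathcal K=0$ by Lemma~\ref{lem:mellin}.

Taking stalks, every fibre $F$ of $a$ has $H^*_c(F)=\C$, concentrated in degree zero. In particular $F$ is nonempty. Since $H_c^{2\dim F}(F)\neq0$, it has dimension zero, and then it is a single point. Thus $a$ is bijective. A bijective morphism of complex varieties with normal target is an isomorphism, by Zariski's main theorem.
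\end{proof}

We now prove the theorem. Write $B=\R^n/\Gamma$. Then $\dim Q=n$, and an affine structure $Y$ on $T^*Q$ has complex dimension $n$.

Suppose first that $B$ is a torus. By Theorem~\ref{thm:units}, there are units $a_1,\dots,a_n$ on $Y$ which represent a basis of $H^1(Y;\Z)$. The morphism $(a_1,\dots,a_n):Y\to(\C^*)^n$ induces an isomorphism on fundamental groups. Both spaces are aspherical, so it is a homotopy equivalence. By Lemma~\ref{lem:iso} it is an isomorphism.

In general, the translations in $\Gamma$ form a normal subgroup of finite index, isomorphic to $\Z^n$. Let $\widetilde Y\to Y$ and $\widetilde Q\to Q$ be the corresponding covers. By the Riemann existence theorem, $\widetilde Y$ is a smooth affine variety and the deck transformations are algebraic. The pullback of $\rho$ to $\widetilde Y$ is exhausting and strictly plurisubharmonic, and its Liouville flow is complete. So $\widetilde Y$ is an affine structure on $T^*\widetilde Q$, by the theorem of Eliashberg and Gromov. The previous paragraph gives $\widetilde Y\cong(\C^*)^n$.

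Every algebraic automorphism of $(\C^*)^n$ is a monomial map followed by a translation. Hence $\pi_1(Y)\cong\Gamma$ acts on the universal cover $\C^n$ of $(\C^*)^n=\C^n/\Z^n$ by maps
\[
w\longmapsto A_\gamma w+c_\gamma,\qquad A_\gamma\in GL_n(\Z),\quad c_\gamma\in\C^n .
\]
The induced affine action on $\Im w\in\R^n$ factors through a finite group, so it has a fixed point. Moving this point to the origin, we may assume that every $c_\gamma$ is real.

The action is then the complexification of a free, properly discontinuous, cocompact affine action on $\R^n$. Its linear part is finite, so it preserves a Euclidean metric. By Bieberbach's theorem, any two such actions of $\Gamma$ are conjugate by a real affine map. Complexifying this map gives an algebraic isomorphism $Y\cong B_\C$. \qed

\section{Examples}\label{sec:examples}

\subsection{Tangent bundles}
The bound $2^n$ in Corollary~\ref{cor:ci} is attained by $(\PP^1)^n$. Nefness cannot be omitted. Smooth projective toric varieties have big tangent bundle \cite{Hsiao}, but the blowup of $\PP^2$ at three general points is toric and has total Betti number $6>2^2$.

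\subsection{Serre's surface}
When $M$ is an elliptic curve, the tangent bundle is nef but not big. The variety $X$ of Section~\ref{sec:twisted} is then Serre's example \cite[Ch.~VI, \S3]{Hartshorne}: it is biholomorphic to $(\C^*)^2$, but its regular functions are constant. So Lemma~\ref{lem:quadratic} fails without bigness, and Corollary~\ref{cor:torus} fails without the word `affine'.

\subsection{Varieties diffeomorphic to a torus}
Let $\mathcal N$ be a line bundle of degree two on an elliptic curve, and let $0\to\cO\to\mathcal E\to\mathcal N\to0$ be a nonsplit extension. Then $\mathcal E$ is ample, so the surface $S=\PP(\mathcal E)\setminus\PP(\mathcal N)$ is affine. It is diffeomorphic to the total space of $\mathcal N^{-1}$. The real bundle $\mathcal N^{-1}\oplus\R$ is oriented of rank three with $w_2=0$, hence trivial. So for $n\ge3$ the affine variety $S\times(\C^*)^{n-2}$ is diffeomorphic to $(\C^*)^n$. It is not a torus, as it contains affine lines. Thus the symplectic form in Theorem~\ref{thm:flat} cannot be ignored.

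\subsection{Nilmanifolds}
Let $N$ be a closed Heisenberg nilmanifold of dimension three, and let $Q=N\times S^k$ with $k\ge2$. The fundamental group of $Q$ has polynomial growth, and its universal cover has the homotopy type of a sphere. Nevertheless $T^*Q$ has no affine structure.

Indeed, suppose $Y$ were one. By Theorem~\ref{thm:units}, there are units $a_1,a_2$ representing a basis of $H^1(Y;\Z)=\Z^2$. Their cup product vanishes rationally. Global logarithmic forms inject into cohomology \cite{Deligne}, so $d\log a_1\wedge d\log a_2=0$. Hence $(a_1,a_2)$ factors through a dominant morphism to a smooth affine curve with $b_1\ge2$. The image of $\pi_1(Y)$ has finite index in the fundamental group of this curve, which is free of rank at least two. This is impossible, since $\pi_1(Y)$ is nilpotent.

\end{document}
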